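\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\setlist[enumerate,1]{label={(\arabic*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\Ad}{\mathbf A}
\newcommand{\p}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\pagestyle{plain}
\title{Strong approximation for pairs of binary forms with a given resultant}
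\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly when the equation $\Res(F,G)=c$, in binary forms of arbitrary degrees over a number field, satisfies strong approximation. The only obstruction is the product formula for the Hasse invariant of a residue pairing, and this remains true after removing a subset of codimension two. It follows that in every degree the rational maps over $\Q$ with everywhere good reduction are Zariski dense in their moduli space. The proof has two parts. Fixing one coefficient turns the resultant into a Hankel determinant. Making one minor of that determinant prime then leaves a single quadratic residue condition, which reciprocity decides.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A variety $U$ over a number field $k$ satisfies \emph{strong approximation} off a finite set of places $S$ if $U(k)$ is dense in $U(\Ad^S)$, where $\Ad^S$ is the ring of ad\`eles with the components in $S$ omitted. For example, strong approximation for $\mathrm{SL}_2$ over $\Q$, off the real place, amounts to the surjectivity of $\mathrm{SL}_2(\Z)\to \mathrm{SL}_2(\Z/\nu)$ for all $\nu\geq1$.

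An element of $\mathrm{SL}_2$ is a pair of linear forms with resultant $1$. For integers $1\le m\le n$ and $c\in k^*$, let
\[
X=X_{m,n,c}=\{(F,G):\Res(F,G)=c\}\subset\A^{m+n+2}
\]
be the variety of pairs of binary forms of degrees $m$ and $n$ with resultant $c$. It is a smooth hypersurface of degree $m+n$. This paper computes the closure of its rational points in $X(\Ad^S)$ for every nonempty finite $S$. We begin with the unobstructed cases.

\begin{hyp}\label{hyp}
One of the following holds.
\begin{enumerate}
\item $m=1$, or $m+n$ is odd.
\item $m\ge3$, and $S$ contains a place that is not complex.
\item $m=2$, and $c$ is either a square in $k$ or a nonsquare in $k_v$ for some $v\in S$.
\end{enumerate}
\end{hyp}

\begin{theorem}\label{intro:SA}
Let $S$ be a nonempty finite set of places of $k$, and let $U\subset X$ be an open subset whose complement has codimension $\geq2$. Then $U$ satisfies strong approximation off $S$ if and only if Hypothesis~\ref{hyp} holds.
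\end{theorem}

When $m+n$ is even, the middle graded piece of $k[x,y]/(F,G)$ carries a nondegenerate symmetric bilinear form $\varphi(F,G)$ of rank $m$; see Definition~\ref{df:residue}. For $P\in X(k_v)$, write $\eps_v(P)=\pm1$ for the Hasse invariant of $\varphi(P)$.

\begin{theorem}\label{intro:obstruction}
Let $S$ and $U$ be as in Theorem~\ref{intro:SA}, and suppose Hypothesis~\ref{hyp} fails. Then the closure of $U(k)$ in $U(\Ad^S)$ is
\[
\Big\{(P_v)\in U(\Ad^S):\prod_{v\notin S}\eps_v(P_v)=1\Big\}.
\]
\end{theorem}

Both statements are deduced from Theorem~\ref{thm:main}. The condition in Theorem~\ref{intro:obstruction} is the Brauer--Manin condition given by the Hasse--Witt class of $\varphi$. Allowing $U\ne X$ answers, for these varieties, Wittenberg's question on the purity of strong approximation \cite{Wit}.

A rational map of degree $d$ over $\Q$ has \emph{everywhere good reduction} if it can be written as $[F:G]$ with $F,G\in\Z[x,y]$ and $\Res(F,G)=\pm1$. Shafarevich finiteness fails for such maps, as monic polynomials show. The question is then whether they are confined to a proper subvariety of the moduli space $\mathcal M_d=\Rat_d/\mathrm{PGL}_2$, which has dimension $2d-2$. Petsche and Stout \cite{PS} proved Zariski density for $d=2$. Silverman \cite{Sil} formulated the general problem as the computation of a \emph{Shafarevich dimension}, the largest dimension of the Zariski closure as the number field and a finite set of permitted bad primes vary, and he treated $d=3$. We obtain the answer in all degrees, over $\Q$ and with no bad primes.

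\begin{theorem}\label{intro:dense}
For all $m$ and $n$, the pairs of forms over $\Z$ with resultant $1$ are dense among the pairs over $\widehat\Z$ with resultant $1$. For every $d\ge2$, the rational maps over $\Q$ with everywhere good reduction are Zariski dense in $\Rat_d$ and in $\mathcal M_d$. Thus the Shafarevich dimension for maps of $\P^1$ of degree $d$ is $2d-2$.
\end{theorem}

This is proved in Section~\ref{sec:good}. There we also show that, for $m\geq3$ and $m+n$ even, the first assertion fails over the integers of every totally imaginary field. The same dichotomy occurs in the congruence subgroup problem \cite{BMS}. We make no claim about endomorphisms of higher-dimensional projective spaces.

Apart from $\mathrm{SL}_2$, the closest earlier case is $m=n=2$. There $X$ is an $\mathrm{SL}_2$-torsor over an affine quadric surface, and strong approximation with Brauer--Manin obstruction for such surfaces is due to Colliot-Th\'el\`ene and Xu \cite{CTX}. Once $m\ge3$, the evident symmetries of $X$ have no dense orbit. The number of variables exceeds the degree by only two, far outside the range of Birch's theorem \cite{Bir}. In a different direction, Evertse and Gy\H{o}ry \cite{EG} prove finiteness theorems for resultant equations when the splitting field of $FG$ is fixed. For $m=n$ the form $\varphi$ is the B\'ezout form, which Cazanave \cite{Caz} used, together with Hankel matrices, to classify rational functions over a field up to algebraic homotopy.

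We now outline the argument. If the leading coefficient of $F$ is fixed and nonzero, the expansion of $G/F$ at infinity identifies the corresponding slice of $X$ with the product of an affine space and a \emph{Hankel hypersurface}
\[
Y=Y_{m,h}=\{\det(s_{i+j})_{0\le i,j<m}=h\}\subset\A^{2m-1},\qquad h\in k^*.
\]
A point of $Y$ is a symmetric matrix, so it too has Hasse invariants.

\begin{theorem}\label{intro:Hankel}
Let $v_0$ be a place of $k$. An adelic point of $Y$ whose Hasse invariants have product $1$ can be approximated in $Y(\Ad^{\{v_0\}})$ by points of $Y(k)$.
\end{theorem}

This is a special case of Theorem~\ref{thm:Hankel}. Let $Q$ be the leading minor of size $m-1$, and let $M$ be the central minor of size $m-2$. The equation of $Y$ is linear in its last variable, with coefficient $Q$, and $-hM$ is a square along the divisor $Q=0$. The minor $Q$ is in turn linear in $s_0$, so it can be made prime. The equation can then be solved integrally provided that $-hM$ is a square modulo that prime, and this follows from the product formula. This use of a prime goes back to Dirichlet's proof of the three squares theorem \cite{Dir}. When $m+n$ is odd, the Hasse invariant of the slices ramifies where the leading coefficient vanishes. We use this to remove the obstruction, as in Harari's fibration method \cite{Har}.

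\section{Binary forms and Hankel matrices}

\subsection{Notation}
We write $\sO_v$ and $\kappa_v$ for the valuation ring and residue field at a finite place $v$, and $(\ ,\ )_v$ for the Hilbert symbol. The Hasse invariant of a diagonal form over $k_v$ is
\[
\eps_v\langle a_1,\dots,a_m\rangle=\prod_{i<j}(a_i,a_j)_v.
\]
It depends only on the isometry class, and
\[
\eps_v(\varphi\perp\psi)=\eps_v(\varphi)\,\eps_v(\psi)\,(\det\varphi,\det\psi)_v.
\]
It equals $1$ for a form that is unimodular at a finite nondyadic place. For a form over $k$, the product of the $\eps_v$ over all places is $1$. The isometry class of a nondegenerate symmetric matrix over $k_v$ is a locally constant function of its entries. See \cite[Chapters V and VI]{Lam}.

Put $f=F(x,1)$ and $g=G(x,1)$, and let $a=F(1,0)$ be the leading coefficient of $F$. We normalize the resultant so that $\Res(F,G)=a^n\prod_{f(\alpha)=0}g(\alpha)$ when $a\ne0$. It is multiplicative in $F$, and
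\begin{equation}\label{eq:linear}
\Res(\alpha x+\beta y,G)=G(-\beta,\alpha).
\end{equation}
In characteristic zero, a nonzero level set of an absolutely irreducible homogeneous polynomial is smooth and geometrically integral. This applies to $X$. We will often use that a nonempty Zariski open subset of a smooth geometrically integral variety is dense in its $k_v$-points.

\subsection{Hankel determinants}
Let $H_j=\det(s_{i+i'})_{0\le i,i'<j}$, with $H_0=1$. Then $H_j$ is linear in $s_{2j-2}$ with coefficient $H_{j-1}$. The \emph{Hankel form} of a point of $Y$ is the form with matrix $(s_{i+j})_{0\le i,j<m}$.

\begin{lemma}\label{lm:Hankel}\
\begin{enumerate}
\item For $j\geq1$, the polynomial $H_j$ is absolutely irreducible. Hence $Y$ is smooth and geometrically integral.
\item Given units $a_1,\dots,a_m$ in a ring, there is a Hankel matrix with $H_j=a_1\cdots a_j$ for $1\le j\le m$, and its form is isometric to $\langle a_1,\dots,a_m\rangle$.
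\item Every form of rank $m$ over $k_v$ whose determinant is $h$ modulo squares is the Hankel form of a point of $Y(k_v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $H_1=s_0$. Let $j\geq2$ and suppose $H_{j-1}$ is irreducible. A nonconstant factor of $H_j$ not involving $s_{2j-2}$ must be a scalar multiple of $H_{j-1}$. But at the point with $s_{j-1}=1$ and all other $s_i=0$, we have $H_{j-1}=0$ and $H_j=\pm1$. This proves (1).

For (2), set the entries of odd index to zero and solve for $s_0,s_2,\dots,s_{2m-2}$ in turn. Gram--Schmidt orthogonalization gives the isometry. For (3), diagonalize the form, change its last entry by a square so that the determinant is $h$, and apply (2).
\end{proof}

Let $m\ge2$. We will use the minors
\begin{align*}
Q&=\det(s_{i+j})_{0\le i,j\le m-2},& M&=\det(s_{i+j})_{1\le i,j\le m-2},\\
N&=\det(s_{i+j+1})_{0\le i,j\le m-2},& N_1&=\det(s_{i+j+1})_{0\le i,j\le m-3},
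\end{align*}
where an empty determinant is $1$. Write $s'=s_{2m-3}$ and $s''=s_{2m-2}$. Then
\begin{equation}\label{eq:linearity}
Q=Ms_0+Q_0,\qquad N=N_1s'+N_0,\qquad H_m=Qs''+R.
\end{equation}
Here $M,Q_0,N_1,N_0$ lie in $\Z[s_1,\dots,s_{2m-4}]$, and $R$ does not involve $s''$. The Desnanot--Jacobi identity reads $MH_m=QQ'-N^2$, where $Q'=\det(s_{i+j})_{1\le i,j\le m-1}$. Setting $s''=0$, and then differentiating in $s'$, gives congruences of integer polynomials
\begin{equation}\label{eq:square}
MR\equiv-N^2,\qquad M\frac{\partial R}{\partial s'}\equiv-2NN_1\pmod Q.
\end{equation}

If $\psi$ is a form over $k_v$ of determinant $\mu\neq0$, and $q\in k_v^*$, then bilinearity of the Hilbert symbol gives
\begin{equation}\label{eq:Hasse}
\eps_v\big(\psi\perp\langle q/\mu,\,h/q\rangle\big)=\eps_v(\psi)\,(\mu,-1)_v\,(q,-h\mu)_v.
\end{equation}

\begin{lemma}\label{lm:values}
Let $m\geq2$. If $v$ is complex, or if $m=2$ and $-h$ is a square in $k_v$, then $\eps_v=1$ on $Y(k_v)$. Otherwise $\eps_v$ takes both values on $Y(k_v)$. If $m\ge3$, $v$ is dyadic and $h\in\sO_v^*$, it takes both values on $Y(\sO_v)$.
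\end{lemma}

\begin{proof}
In the first two cases, either all Hilbert symbols are trivial or the form is a hyperbolic plane. In the remaining cases choose a diagonal form $\psi$ of rank $m-2$ and determinant $\mu$ such that $-h\mu$ is not a square. Then \eqref{eq:Hasse} takes both values as $q$ varies, and Lemma~\ref{lm:Hankel}(2) applies.

For dyadic $v$, the group $k_v^*/k_v^{*2}$ has order at least $8$, and the units form a subgroup of index $2$. Since the Hilbert symbol is nondegenerate, it is not trivial on this subgroup. So $q$ and the entries of $\psi$ can be taken to be units.
\end{proof}

\subsection{Slices of the resultant hypersurface}
Let $X_a\subset X$ be the locus where $F$ has leading coefficient $a$. If $a$ is invertible, expand
\[
\frac gf=p(x)+\sum_{i\ge0}s_ix^{-i-1},\qquad \deg p\le n-m.
\]
For a polynomial $u$, let $\tau(u)$ be the coefficient of $x^{-1}$ in $u/f$. It depends only on $u$ modulo $f$, and $s_i=\tau(x^ig)$. Thus $(s_{i+j})_{0\le i,j<m}$ is the matrix of the pairing $\tau(guu')$ on polynomials modulo $f$.

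\begin{proposition}\label{pr:slice}
Over any ring in which $a$ and $c$ are units, the map
\[
(F,G)\longmapsto\big((p,s_{2m-1}),\,(s_0,\dots,s_{2m-2})\big)
\]
is an isomorphism
\[
X_a\cong\A^{n-m+2}\times Y_{m,h},\qquad h=(-1)^{m(m-1)/2}\,c\,a^{-(m+n)}.
\]
\end{proposition}

\begin{proof}
The matrix $(\tau(x^{i+j}))$ vanishes above the antidiagonal and has entries $1/a$ on it. Multiplication by $g$ modulo $f$ has determinant $a^{-n}\Res(F,G)$. Hence
\[
H_m=(-1)^{m(m-1)/2}a^{-(m+n)}\Res(F,G).
\]

Conversely, let $p$ and $s_0,\dots,s_{2m-1}$ be given with $H_m=h$. The coefficients of $f=\sum_j f_jx^j$ must satisfy $f_m=a$ and $\sum_jf_js_{i+j}=0$ for $0\le i<m$. These equations have a unique solution because $h$ is a unit. Then $g$ must be the polynomial part of $f\cdot(p+\sum_{i<2m}s_ix^{-i-1})$. The remaining part of this product is $O(x^{-m-1})$, so $g/f$ has the prescribed expansion up to $O(x^{-2m-1})$.
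\end{proof}

\subsection{The residue form}
Suppose $m+n=2e+2$ is even, so that $m-1\le e\le n-1$. Let $F,G$ have unit resultant over a ring $\Lambda$. Write $F=xF_1+yF_2$ and $G=xG_1+yG_2$ with $F_i,G_i$ homogeneous, and put $\delta=F_1G_2-F_2G_1$. We use the following duality for the complete intersection $A=\Lambda[x,y]/(F,G)$; see \cite{SS}. Each graded piece of $A$ is a finite projective $\Lambda$-module. The top piece $A_{2e}$ is free on the class of $\delta$, which is independent of the choices. Multiplication $A_e\times A_e\to A_{2e}$ is a perfect pairing.

\begin{definition}\label{df:residue}
The \emph{residue form} $\varphi(F,G)$ is the form on $A_e$ defined by $uu'=\varphi(u,u')\,\delta$.
\end{definition}

The construction commutes with base change, so it gives a vector bundle with a nondegenerate form on $X$. In particular, the isometry class of $\varphi$ is locally constant on $X(k_v)$. If $v$ is finite and nondyadic and $c\in\sO_v^*$, then $\eps_v=1$ on $X(\sO_v)$.

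\begin{lemma}\label{lm:compare}
If $a$ is a unit in $\Lambda$, then $\varphi(F,G)$ is isometric to the Hankel form of $g/f$.
\end{lemma}

\begin{proof}
Setting $y=1$ identifies $(\Lambda[x,y]/F)_j$ with $\Lambda[x]/f$ for $j\ge m-1$. So $A_e=\Lambda[x]/f$, and $A_{2e}$ is the quotient of $\Lambda[x]/f$ by the elements $gu$ with $\deg u\le m-2$. As $g$ is invertible modulo $f$, the map $u\mapsto\tau(u/g)$ is a linear functional on $A_{2e}$. Since $y\delta=F_1G-G_1F$, its value on $\delta$ is $\tau(F_1(x,1))=1$. Therefore $\varphi(u,u')=\tau(uu'/g)$, and multiplication by $g$ is the required isometry.
\end{proof}

\section{Approximation in affine space}

In this section and the next two, fix a place $v_0$. The letter $T$ denotes a nonempty finite set of places that omits $v_0$ and contains all other archimedean and dyadic places. We put $T^+=T\cup\{v_0\}$.

Let $Z\subset\A^r_k$ be closed. A point of $\sO_v^r$ \emph{avoids $Z$ at $v$} if its reduction is not in the closure of $Z$ in $\A^r_{\sO_k}$. If $V\subset\A^r_k$ is closed and $U=V\setminus Z$, we write $U(\sO_v)$ for the set of points of $V$ with coordinates in $\sO_v$ that avoid $Z$ at $v$. The sets
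\begin{equation}\label{eq:basic}
\prod_{v\in T}W_v\times\prod_{v\notin T^+}U(\sO_v),\qquad W_v\subset U(k_v)\text{ open},
\end{equation}
form a basis for the topology of $U(\Ad^{\{v_0\}})$.

We need a standard form of Dirichlet's theorem, and include the proof to account for the condition at $v_0$.

\begin{lemma}\label{lm:Dirichlet}
Let $W_v\subset k_v^*$ be nonempty and open for $v\in T$, and let $\theta\in k_{v_0}^*$. For infinitely many primes $\p\notin T^+$, there is $q\in k^*$ such that
\begin{enumerate}
\item $q\in W_v$ for $v\in T$, and $q\in\theta k_{v_0}^{*2}$;
\item $\ord_\p q=1$, and $q$ is a unit outside $T^+\cup\{\p\}$.
\end{enumerate}
Moreover, $|q|_{v_0}$ can be made arbitrarily large.
\end{lemma}

\begin{proof}
Let $J$ be the subgroup $k^*\cdot k_{v_0}^{*2}\cdot\prod_{v\notin T^+}\sO_v^*$ of the id\`eles, and let $\Gamma$ be the quotient of the id\`eles by its closure. The group of id\`ele classes of norm one is compact, and the absolute values of $k_{v_0}^{*2}$ are cocompact in $\mathbb R_{>0}$. So $\Gamma$ is compact.

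Let $\pi_\p$ be an id\`ele with a uniformizer at $\p$ and $1$ elsewhere. The $L$-function of a nontrivial unitary id\`ele class character is holomorphic and nonzero at $s=1$ \cite[Chapters VII and XIII]{Weil}. Hence, for a character $\chi$ of $\Gamma$, the sum $\sum_{\p\notin T^+}\chi(\pi_\p)(\#\kappa_\p)^{-s}$ stays bounded as $s\to1^+$ if $\chi\neq1$, and tends to infinity if $\chi=1$. By the Stone--Weierstrass theorem, every nonempty open subset of $\Gamma$ contains the class of $\pi_\p^{-1}$ for infinitely many $\p$.

Apply this to the image of
\[
W=\prod_{v\in T}W_v\times\theta k_{v_0}^{*2}\times\prod_{v\notin T^+}\sO_v^*.
\]
Since $W$ is open, $W\overline J=WJ$. We obtain $q\in k^*$ with $q\pi_\p^{-1}\in W$, which gives (1) and (2). If we first shrink the $W_v$ to be bounded, the product formula shows that $|q|_{v_0}\to\infty$ as $\#\kappa_\p\to\infty$.
\end{proof}

Without the condition at $v_0$, the next lemma is due to Cao and Xu \cite{CX} and to Wei \cite{Wei}.

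\begin{lemma}\label{lm:affine}
Let $Z\subset\A^r_k$ be closed of codimension $\ge2$, possibly empty, and let $T$ be sufficiently large in terms of $Z$. Let $W_v\subset k_v^r$ be nonempty and open for $v\in T^+$, and suppose $W_{v_0}$ is stable under multiplication by $k_{v_0}^{*2}$. Then there is a point of $k^r$ that lies in $W_v$ for all $v\in T^+$, and that is integral and avoids $Z$ at all $v\notin T^+$.
\end{lemma}

\begin{proof}
We may assume $r>0$. Take $T$ so large that, for every $v\notin T^+$, some point of $\sO_v^r$ avoids $Z$. By strong approximation for the additive group, choose $p\in k^r\setminus Z$, integral outside $T^+$ and lying in $W_v$ for $v\in T$. Let $T_1$ be the finite set of $v\notin T^+$ at which $p$ fails to avoid $Z$.

The vectors $u$ for which $p+\bar k u$ meets $Z$ lie in a proper closed subset of $\A^r$. By weak approximation, choose $u\in k^r\cap W_{v_0}$ outside this subset, such that $p+u$ is integral and avoids $Z$ at each $v\in T_1$. There is a finite set $T_2\supset T_1$, disjoint from $T^+$, such that for $v\notin T^+\cup T_2$ and every $t\in\sO_v$ the point $p+tu$ is integral and avoids $Z$.

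For $v\in T\cup T_2$, the set of $t\in k_v^*$ for which $p+tu$ satisfies the required condition at $v$ is open. It contains $1$ if $v\in T_1$, and all sufficiently small $t\ne0$ otherwise. Lemma~\ref{lm:Dirichlet}, applied to $T\cup T_2$, gives $t$ in all these sets that is integral outside $T^+\cup T_2$ and is a square of large absolute value at $v_0$. Then $p+tu=t(u+p/t)$ also lies in $W_{v_0}$.
\end{proof}

\section{Integral points on the Hankel hypersurface}

For a point of $\A^r\times Y$, the Hankel form and its invariants $\eps_v$ refer to the second factor.

\begin{theorem}\label{thm:Hankel}
Let $V=\A^r\times Y_{m,h}$, let $Z\subset V$ be closed of codimension $\ge2$, and put $U=V\setminus Z$. Suppose $(P_v)\in U(\Ad)$ satisfies $\prod_v\eps_v(P_v)=1$. Then every neighborhood of $(P_v)_{v\ne v_0}$ contains a point of $U(k)$ whose Hankel form is isometric over $k_{v_0}$ to that of $P_{v_0}$.
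\end{theorem}

\begin{proof}
If $m=1$, then $Y$ is a point and Lemma~\ref{lm:affine} applies. Let $m\ge2$ and $\rho=r+2m-4$. Let $\xi\in\A^\rho$ consist of the coordinates of $\A^r$ together with $s_1,\dots,s_{2m-4}$. By \eqref{eq:linearity},
\[
V=\{(\xi,s_0,s',s''):Qs''+R=h\},
\]
and $\dim Z\le\rho$. We will choose $\xi$, $s_0$ and $s'$ in this order.

\smallskip\noindent\emph{Preparations.}
Let $Z_1\subset\A^{\rho+1}$ be the closure of the set of $(\xi,s_0)$ over which $Z$ has an infinite fiber, so that $\dim Z_1\le\rho-1$. Let $Z_2\subset\A^\rho$ be the closed set of $\xi$ for which $\{\xi\}\times\A^1$ is contained in $Z_1\cup\{Q=0\}$. Since $Q=H_{m-1}$ is irreducible, $M$ and $Q_0$ are coprime. It follows that $Z_2$ has codimension $\ge2$. For dimension reasons, there are nonzero polynomials $D(\xi)$ and $E(\xi,s_0)$ over $\sO_k$ such that $D$ vanishes on $Z_1$ and $E$ vanishes on $Z$. We take $D$ to be a multiple of $MN_1$.

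We may assume that the given neighborhood has the form \eqref{eq:basic}, with $T$ as large as we wish. Take $T$ such that Lemma~\ref{lm:affine} applies to $Z_2$, and such that for $v\notin T^+$ the element $h$ is a unit and the following hold.
\begin{enumerate}[label=(\alph*)]
\item If $\xi\in\sO_v^\rho$ avoids $Z_2$, there is $s_0\in\sO_v$ such that $(\xi,s_0)$ avoids $Z_1$ and $Q(\xi,s_0)$ is a unit.
\item If $(\xi,s_0)\in\sO_v^{\rho+1}$ avoids $Z_1$, then fewer than $\#\kappa_v$ points of the reduction of $Z$ lie over its reduction.
\end{enumerate}
These hold for almost all $v$. Indeed, the projections $Z_1\cup\{Q=0\}\to\A^\rho$ and $Z\to\A^{\rho+1}$ are quasi-finite away from $Z_2$ and $Z_1$ respectively. They remain so modulo almost all primes, with fibers of bounded size.

Since $\eps_v(P_v)=1$ for $v\notin T^+$, we have
\begin{equation}\label{eq:product}
\prod_{v\in T^+}\eps_v(P_v)=1.
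\end{equation}
The polynomial $DEQ$ does not involve $s''$, so it is not identically zero on $V$. After moving the $P_v$ slightly for $v\in T^+$, we may assume it is nonzero at these points. On $Q\ne0$, the coordinate $s''=(h-R)/Q$ is a continuous function of the others. So for $v\in T$ there is a product neighborhood $W_v^1\times W_v^2\times W_v^3$ of the coordinates $(\xi,s_0,s')$ of $P_v$ with the following properties. On it $DEQ\ne0$, the corresponding points of $V$ lie in $W_v$, and their Hankel forms are isometric to that of $P_v$.

\smallskip\noindent\emph{The choice of $\xi$.}
Let $\psi(\xi)$ be the form with matrix $(s_{i+j})_{1\le i,j\le m-2}$. Its determinant is $M$. The set of $\xi\in k_{v_0}^\rho$ for which $\psi(\xi)$ is isometric to $\psi(P_{v_0})$ is open, nonempty and stable under multiplication by squares. By Lemma~\ref{lm:affine}, choose $\xi\in k^\rho$ in this set and in $W_v^1$ for $v\in T$, such that $\xi$ is integral and avoids $Z_2$ outside $T^+$. From now on $M,Q_0,N_1,N_0,D$ and $\psi$ denote their values at $\xi$. Note that $D\ne0$.

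\smallskip\noindent\emph{The choice of $s_0$.}
Let $T'$ be the finite set of $v\notin T^+$ at which $D$ is not a unit. Call $s_0\in k_v$ acceptable if $v\in T$ and $s_0\in W_v^2$, or if $v\in T'$ and $s_0$ satisfies (a). The map $s_0\mapsto Ms_0+Q_0$ sends the acceptable values onto a nonempty open subset of $k_v^*$. Apply Lemma~\ref{lm:Dirichlet} to these open sets, for $v\in T\cup T'$, with $\theta=Q(P_{v_0})$. We obtain an element $q$ and a prime $\p\notin T^+\cup T'$. Put
\[
s_0=(q-Q_0)/M.
\]
Then $s_0$ is acceptable at $T\cup T'$. Outside $T^+\cup T'$, the elements $D$, $M$ and $N_1$ are units. Consequently $(\xi,s_0)$ is integral and avoids $Z_1$ at every $v\notin T^+$. The value $Q(\xi,s_0)=q$ is a uniformizer at $\p$ and a unit at all other $v\notin T^+$.

\smallskip\noindent\emph{Reciprocity.}
Consider the form
\[
\Phi=\psi\perp\langle q/M,\ h/q\rangle
\]
over $k$. Its summand $\psi\perp\langle q/M\rangle$ is isometric to the leading block $(s_{i+j})_{0\le i,j\le m-2}$, which has determinant $q$. Hence, over any extension of $k$, every point of $V$ above $(\xi,s_0)$ has Hankel form isometric to $\Phi$.

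For $v\in T$, it follows that $\Phi$ is isometric over $k_v$ to the Hankel form of $P_v$. The same holds at $v_0$, by the choice of the isometry class of $\psi$ and the square class of $q$. For $v\notin T^+\cup\{\p\}$, the leading block is unimodular and $h/q$ is a unit, so $\eps_v(\Phi)=1$. The product formula and \eqref{eq:product} now give $\eps_\p(\Phi)=1$. Since $\psi$ is unimodular at $\p$, formula \eqref{eq:Hasse} yields $(q,-hM)_\p=1$. That is,
\begin{equation}\label{eq:residue}
-hM\text{ is a nonzero square modulo }\p.
\end{equation}

\smallskip\noindent\emph{The choice of $s'$.}
For $v\notin T^+$, let $B_v$ be the set of $s'\in\sO_v$ such that $s''=(h-R)/q$ is integral and $(\xi,s_0,s',s'')$ avoids $Z$. This set is open. It is all of $\sO_v$ when $qE(\xi,s_0)$ is a unit, hence for almost all $v$. For $v\ne\p$ it is nonempty by (b).

At $\p$, the coefficient $N_1$ is a unit. By \eqref{eq:residue}, we can choose $s'\in\sO_\p$ so that $N=N_1s'+N_0$ satisfies $N^2\equiv-hM$ modulo $\p$. Then \eqref{eq:square} shows that $R\equiv h$ modulo $\p$, so that $s''$ is integral. It also shows that $\partial R/\partial s'$ is a unit. Replacing $s'$ by $s'+qt$, with $t\in\sO_\p$, changes $s''$ by $-t\,\partial R/\partial s'$ modulo $\p$. So $s''$ can be given any residue, and $B_\p$ is nonempty by (b).

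By strong approximation for the additive group, choose $s'\in k$ lying in $W_v^3$ for $v\in T$ and in $B_v$ for $v\notin T^+$. The resulting point of $V(k)$ is not in $Z$, because $E(\xi,s_0)\neq0$. It lies in \eqref{eq:basic}, and its Hankel form is $\Phi$.
\end{proof}

\section{Varying the leading coefficient}

Let $Z\subset X$ be closed of codimension $\ge2$, and put $U=X\setminus Z$ and $U_a=U\cap X_a$. Thus $\dim Z\le m+n-1$, while the slices $X_a$ have dimension $m+n$. We use the Lang--Weil estimate \cite{LW}: a geometrically integral variety of dimension $r$ and bounded degree over a field with $\ell$ elements has $\ell^r+O(\ell^{r-1/2})$ points, and a closed subset of smaller dimension and bounded degree has $O(\ell^{r-1})$.

\begin{lemma}\label{lm:local}
Every slice $X_a$ with $a\in k$ has a $k$-point. For all but finitely many $v$, the following hold.
\begin{enumerate}
\item For every $a\in\sO_v$, the set $U(\sO_v)$ contains a point with leading coefficient $a$.
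\item If $m\ge2$, $m+n$ is odd and $a$ is a uniformizer, then the Hasse invariant of the Hankel form takes both values on these points.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b$ be the coefficient of $x^n$ in $G$. By \eqref{eq:linear},
\[
\Res\big(x^{m-1}(ax+y),\ bx^n+y^n\big)=(-1)^nb+a^n.
\]
Taking $b=(-1)^n(c-a^n)$ gives a point of $X_a$ at which $\partial\Res/\partial b=\pm1$. The reduction of $X_a$ at $v$ therefore has a smooth $\kappa_v$-point, and the component through this point is geometrically integral. If $\kappa_v$ is large, this component has a $\kappa_v$-point outside the reduction of $Z$ at which $\partial\Res/\partial b\neq0$. Hensel's lemma gives (1).

For (2), assume $v$ is nondyadic and $c$ is a unit. Let $a'$ be the coefficient of $x^{m-1}y$ in $F$, and consider a point of $X_a(\sO_v)$ at which $a'$ is a unit. By Hensel's lemma $f=(ax+u)f_0$, where $f_0\in\sO_v[x]$ is monic of degree $m-1$ and $u\equiv a'$. The Hankel form splits accordingly as the orthogonal sum of a form of rank one and a form $\psi_0$ on $k_v[x]/f_0$.

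Write $\Nm$ for the norm from $\sO_v[x]/f_0$ to $\sO_v$. We have
\[
c=G(-u,a)\Nm(g),\qquad G(-u,a)\equiv(-1)^nbu^n,\qquad\Nm(ax+u)\equiv u^{m-1},
\]
with congruences modulo $a$. So $g/(ax+u)$ is a unit of $\sO_v[x]/f_0$. By partial fractions, $\psi_0$ is the Hankel form attached to this unit and to $f_0$. It is therefore unimodular, with
\[
\det\psi_0=\pm\frac{\Nm(g)}{\Nm(ax+u)}\equiv\frac{\eta\,c}{b\,u^{m+n-1}},
\]
where the sign $\eta$ depends only on $m$ and $n$. By Proposition~\ref{pr:slice}, the determinant of the whole form has odd valuation. Its Hasse invariant is thus the quadratic residue symbol of $\det\psi_0$. Since $m+n-1$ is even, this is the symbol of $\eta cb$.

By Hensel's lemma, it remains to find smooth $\kappa_v$-points of the slice $X_0$, outside the reduction of $Z$, with $a'\ne0$ and with $b$ in either square class. The pairs
\[
F=x^{m-2}y(x-y),\qquad G=bx^n+b'xy^{n-1}+y^n,\qquad(-1)^nb(b+b'+1)=c
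\]
form a copy of $\mathbb G_m$ in $X_0$, with coordinate $b$. Along it $a'=1$, and $X_0$ is smooth because $\partial\Res/\partial b'\ne0$. Let $C$ be the connected component, containing this curve, of the smooth locus of $X_0\cap\{a'b\ne0\}$. It is geometrically integral. The unit $b$ has no square root on $C_{\bar k}$, since it has none on the curve. So the double cover $t^2=b$ of $C$ is geometrically integral. For almost all $v$, the same is then true of the covers $\theta t^2=b$ of the reduction of $C$, for all $\theta\in\kappa_v^*$. The Lang--Weil estimate gives the required points.
\end{proof}

\begin{theorem}\label{thm:main}
Let $(P_v)\in U(\Ad)$. If $m+n$ is even, assume that $\prod_v\eps_v(P_v)=1$. Then every neighborhood of $(P_v)_{v\ne v_0}$ contains a point $P\in U(k)$. In the even case, $P$ can be chosen so that $\varphi(P)$ is isometric to $\varphi(P_{v_0})$ over $k_{v_0}$.
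\end{theorem}

\begin{proof}
Take the neighborhood in the form \eqref{eq:basic}, with $T$ so large that $c$ is a unit and Lemma~\ref{lm:local} holds outside $T^+$. In the even case, shrink the $W_v$ so that the isometry class of $\varphi$ is constant on each. We may assume that $P_v$ has nonzero leading coefficient for $v\in T^+$.

The substitution $(F,G)\mapsto(\lambda^mF,\lambda^{-n}G)$ preserves $X$ and multiplies the leading coefficient by $\lambda^m$. So for $v\in T$, the leading coefficients of the points of $W_v$ contain a nonempty open subset of $k_v^*$. Remove from it the finitely many values $a$ for which $Z\cap X_a$ has codimension one in $X_a$. Lemma~\ref{lm:Dirichlet} gives $a\in k^*$ in all these open sets, integral outside $T^+$, and a uniformizer at one place $w\notin T^+$.

Choose $P_v'\in W_v\cap U_a(k_v)$ for $v\in T$. By Lemma~\ref{lm:local}(1), choose $P_v'\in U(\sO_v)\cap U_a(k_v)$ for $v\notin T^+$. Proposition~\ref{pr:slice} identifies $U_a$ with the complement of a closed subset of codimension $\ge2$ in $\A^{n-m+2}\times Y_{m,h}$. We now choose $P_{v_0}'$ and arrange that the Hasse invariants of the Hankel forms of the $P'_v$ have product $1$.

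Suppose $m+n$ is even. By Proposition~\ref{pr:slice} and Lemma~\ref{lm:compare}, the determinant of $\varphi(P_{v_0})$ is $h$ modulo squares. Lemma~\ref{lm:Hankel}(3), followed by a small perturbation, gives $P'_{v_0}\in U_a(k_{v_0})$ with Hankel form isometric to $\varphi(P_{v_0})$. By Lemma~\ref{lm:compare}, the Hankel and residue forms agree on $U_a$. Hence $\eps_v(P_v')=\eps_v(P_v)$ for $v\in T^+$, and both sides are $1$ for all other $v$. So the product is $1$.

Suppose $m+n$ is odd. Choose any $P_{v_0}'\in U_a(k_{v_0})$. If $m=1$, all the invariants are $1$. If $m\ge2$ and their product is $-1$, change $P_w'$ using Lemma~\ref{lm:local}(2).

In both cases Theorem~\ref{thm:Hankel} applies to $(P_v')$, and gives the required point of $U_a(k)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{intro:SA} and~\ref{intro:obstruction}]
The variety $X$ is smooth and has a $k$-point, so $U(k_v)\neq\emptyset$ for all $v$. By Lemma~\ref{lm:local}(1), $U(\Ad)\neq\emptyset$. In particular, any point of $U(\Ad^S)$ extends to a point of $U(\Ad)$. If $m=1$ or $m+n$ is odd, Theorem~\ref{thm:main} with any $v_0\in S$ gives strong approximation.

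Let $m\ge2$ and let $m+n$ be even. For $m=2$ we have $-h=c$ modulo squares. By Lemmas~\ref{lm:values} and~\ref{lm:compare} and local constancy, $\eps_v$ is identically $1$ on $U(k_v)$ if $v$ is complex, or if $m=2$ and $c\in k_v^{*2}$. At every other place it takes both values.

If Hypothesis~\ref{hyp} holds, then either $\eps_v$ is identically $1$ for all $v$, or it takes both values for some $v\in S$. So any point of $U(\Ad^S)$ extends to an adelic point with product $1$, and Theorem~\ref{thm:main} applies.

If Hypothesis~\ref{hyp} fails, then $\eps_v$ is identically $1$ for all $v\in S$. The function $\prod_{v\notin S}\eps_v$ is locally constant on $U(\Ad^S)$, and it equals $1$ on $U(k)$ by the product formula. By Theorem~\ref{thm:main}, the set where it equals $1$ is the closure of $U(k)$. This set is proper, because $\eps_v$ takes both values at some $v\notin S$. For $m\ge3$ any finite place will do. For $m=2$, the element $c$ is not a square in $k$, and hence is not a square in some $k_v$.
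\end{proof}

\section{Rational maps with good reduction}\label{sec:good}

\subsection{Over the integers}

\begin{proof}[Proof of Theorem~\ref{intro:dense}]
For $k=\Q$, $S=\{\infty\}$ and $c=1$, Hypothesis~\ref{hyp} holds for all $m$ and $n$. By Theorem~\ref{intro:SA}, $X(\Z)$ is dense in the open subset $X(\widehat\Z)$ of $X(\Ad^S)$. This subset contains $(x^m,y^n)$. Hence $X(\Z)$ is dense in the nonempty open subset $X(\Z_p)$ of $X(\Q_p)$, for any prime $p$. As $X$ is smooth and geometrically integral, $X(\Z)$ is Zariski dense in $X$.

For $m=n=d$, the map $X\to\Rat_d$ given by $(F,G)\mapsto[F:G]$ is surjective on geometric points, and so is $\Rat_d\to\mathcal M_d$. The remaining assertions follow.
\end{proof}

\begin{corollary}
Let $\nu$ be prime to $\gcd(m,n)$. Every pair of binary forms of degrees $m,n$ over $\Z/\nu$ with resultant $1$ lifts to a pair over $\Z$ with resultant $1$.
\end{corollary}

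\begin{proof}
Let $p^j$ exactly divide $\nu$, with $j\geq1$. Any lift of the pair to $\Z_p$ has resultant in $1+p^j\Z_p$. One of $m,n$ is prime to $p$, so multiplying $F$ or $G$ by an element of $1+p^j\Z_p$ makes the resultant $1$. Now apply Theorem~\ref{intro:dense}.
\end{proof}

\subsection{Over totally imaginary fields}

\begin{corollary}
Let $m\ge3$, let $m+n$ be even, and let $c=1$. Then $X(\sO_k)$ is dense in $\prod_{v\nmid\infty}X(\sO_v)$ if and only if $k$ has a real place. It is always dense in the product from which one dyadic place is omitted.
\end{corollary}

\begin{proof}
Let $S$ be the set of archimedean places. If one of them is real, apply Theorem~\ref{intro:SA}. Otherwise Theorem~\ref{intro:obstruction} applies. By Lemma~\ref{lm:values} and Proposition~\ref{pr:slice} with $a=1$, the invariant $\eps_v$ takes both values on $X(\sO_v)$ at every dyadic place. So the product condition fails for some integral adelic point, and it can always be restored by changing the component at a chosen dyadic place.
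\end{proof}

\begin{remark}
The pairs $(x^3,\,y^3)$ and $(x^3-2xy^2,\ y^3-x^2y)$ both have resultant $1$. Their residue forms over $\Q$ are $\langle1,1,-1\rangle$ and $\langle-1,-1,-1\rangle$, with Hasse invariants $1$ and $-1$ over $\Q_2$. The prime $2$ splits in $k=\Q(\sqrt{-7})$. So no pair of cubics over $\sO_k$ with resultant $1$ is very close to the first pair at one dyadic place and to the second pair at the other.
\end{remark}

\subsection{Unimodular lattices}
If $F,G\in\Z[x,y]$ have degree $d$ and resultant $\pm1$, then $\varphi(F,G)$ is a unimodular lattice of rank $d$. The control at $v_0$ in Theorem~\ref{thm:Hankel} shows which genera occur.

\begin{corollary}
Every genus of unimodular lattices of rank $d\geq1$ over $\Z$ contains the residue form of a pair of forms of degree $d$ with resultant $\pm1$. In particular, $E_8$ is the residue form of an endomorphism of $\P^1_\Z$ of degree $8$.
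\end{corollary}

\begin{proof}
We use three facts from \cite[Chapters 15 and 16]{CS}. The genus of a unimodular lattice is determined by its signature and parity. An even unimodular lattice is a sum of hyperbolic planes over each $\Z_p$. The lattice $E_8$ is alone in its genus.

By Proposition~\ref{pr:slice} and Lemma~\ref{lm:compare}, with $a=1$, it suffices to find an integral Hankel matrix in the given genus. For an odd genus, apply Lemma~\ref{lm:Hankel}(2) with $a_i=\pm1$.

Let $L$ be even unimodular of rank $d$. Then $d$ is even and $h=\det L=(-1)^{d/2}$. The Hankel matrix with $s_{d-1}=1$ and all other $s_i=0$ is a sum of hyperbolic planes. Take it as $P_p\in Y_{d,h}(\Z_p)$ for every prime $p$. By Lemma~\ref{lm:Hankel}(3), take $P_\infty$ with the signature of $L$. The Hankel forms of these points are the localizations of $L\otimes\Q$, so their Hasse invariants have product $1$. Theorem~\ref{thm:Hankel}, with $v_0=\infty$, gives an integral Hankel matrix of determinant $h$ that has the signature of $L$ and is congruent to $P_2$ modulo $2$. Its diagonal entries are even, so it lies in the genus of $L$.
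\end{proof}

\end{document}
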